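\documentclass[10pt,leqno,oneside]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{{\bf D}}
\newcommand{\Rm}{{\bf Rm}}
\newcommand{\Su}{{\mathcal S}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\n}{\noindent}
\newcommand{\vs}{\vspace{0.2cm}}
\newcommand{\ep}{\hspace{\stretch{1}}$\Box$}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Example}{Example}

\begin{document}

\begin{center}
{\Large\bf Isoperimetric non-collapse and the Bel-Robinson energy in the Constant Mean Curvature gauge.}

\vspace{0.6cm}
\begin{minipage}[c]{11cm}
{\small We prove that a vacuum Einstein flow in the Constant Mean Curvature gauge, over a closed three-manifold, can end at a finite non-zero value of the mean curvature only if its Bel-Robinson energy is unbounded. Nothing is assumed about the volume radius, the diameter or the lapse. This is the continuation criterion that Reiris recorded as an open conjecture. The main new ingredient is a differential inequality for the isoperimetric constant of the slices, valid for any foliation with non-negative energy density, which rules out collapse in finite time.}

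\tableofcontents
\end{minipage}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\newpage
\section{Introduction.}\label{S1}

{\it Throughout, $\Sigma$ is a closed, connected and oriented three-manifold, and all flows are smooth. The dimension enters in an essential way, through the Gauss-Bonnet theorem.}

\vs
In the Constant Mean Curvature (CMC) gauge a vacuum space-time is a flow $(g,K,N)$ of metrics, second fundamental forms and lapses on $\Sigma$, with the mean curvature $k=tr_{g}K$ as time. Its basic curvature integral is the Bel-Robinson energy
\[
Q_{0}=\int_{\Sigma}|E|^{2}+|B|^{2}\,dv_{g},
\]
where $E$ and $B$ are the electric and magnetic parts of the space-time curvature $\Rm$. Suppose that the flow is defined until a finite time $k_{*}\neq 0$. Anderson \cite{An} showed that it extends if $\Rm$ is bounded pointwise. Two further criteria are the following.

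\vs
{\it (Continuation I, Reiris \cite{Re1}). The flow extends if $Q_{0}$, the first order Bel-Robinson energy $Q_{1}$ and the reciprocal of the volume radius stay bounded.}

\vs
{\it (Continuation II, Wang \cite{Wa}, improving on Klainerman and Rodnianski \cite{KR}). The flow extends if $\|K\|_{L^{\infty}}+\|\nabla\ln N\|_{L^{\infty}}$ is integrable in time.}

\vs
\n Each of these hypotheses implies that $Q_{0}$ is bounded. In \cite{Re2} Reiris records the conjecture that a bound on $Q_{0}$ is enough by itself. He sketches a proof (Proposition 3 there) that the flow extends if the $L^{4}$-norm of $\Rm$ and the diameter stay bounded, conditionally on his conjectures about scalar curvature and collapse.

At the level of $Q_{0}$ the fundamental result is the bounded $L^{2}$ curvature theorem of Klainerman, Rodnianski and Szeftel \cite{KRS}, localized by Czimek \cite{Cz1,Cz2}.

\vs
{\it (Continuation III). For maximal, asymptotically flat data, the time of existence is controlled from below by $\|Ric\|_{L^{2}}$, $\|\nabla K\|_{L^{2}}$ and the reciprocal of the volume radius.}

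\vs
\n Two things separate this statement from the conjecture. The first is collapse. Each application of it may lose a fixed factor in the volume radius, so the successive times of existence may have a finite sum. Estimates for a single slice cannot prevent this: closed hyperbolic manifolds of bounded volume, with $K=-g$, are CMC states with $Q_{0}=0$ and arbitrarily long thin parts. One has to show that such parts do not form in finite time. The second is that CMC slices are not maximal. Chen and Wu \cite{CW} have recently constructed maximal foliations near non-maximal asymptotically flat data, but under conditions that involve derivatives of the curvature.

We overcome both difficulties and prove the conjecture (Theorem \ref{T1}). In particular Proposition 3 of \cite{Re2} holds unconditionally, with $L^{2}$ in place of $L^{4}$ and without the diameter. The Riemannian conjectures of \cite{Re2} are neither used nor proved here.

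The mechanism against collapse (Theorem \ref{T2}) is as follows. The isoperimetric constant changes at a rate bounded by the average of $N|K|$ over an optimal surface. By the energy constraint $R=|K|^{2}-k^{2}$, stability bounds the integral of $|K|^{2}$ over that surface in terms of its area and its Euler characteristic. Only small spheres can spoil the estimate, and we show that in the collapsed regime there are none. The idea of following an isoperimetric ratio along a flow is Hamilton's \cite{Ha}, and the use of the Gauss equation in the stability inequality is due to Schoen and Yau \cite{SY}. Reiris \cite{Re2} proposed stable surfaces as a tool against collapse on a fixed slice. In symmetric cosmologies, Creminelli, Hershkovits, Senatore and Vasy \cite{CHSV} combined stability with the constraint to follow the area of minimal orbits.

The article is arranged as follows. Section \ref{S2} contains the statements and the proof of the isoperimetric estimate. In Section \ref{S3} we control the states of a flow with bounded $Q_{0}$, and bend its slices so that they become maximal on a small ball. In Section \ref{S4} we prove the continuation criterion and give a consequence for long-time flows.

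\vs
{\sf Notation.} The shift is zero, so ${\bf g}=-N^{2}dt^{2}+g(t)$ and $\dot g=-2NK$. The future unit normal is $T=\partial_{t}/N$ and the space-time connection is $\D$. Space-time tensors are measured with $N^{2}dt^{2}+g$. In vacuum $|\Rm|^{2}$ is then comparable to $|E|^{2}+|B|^{2}$. We write $|\Omega|$ for the volume of a set, $P(\Omega)$ for its perimeter and $V=|\Sigma|$. The space $H^{i,p}$ consists of tensors with $i$ derivatives in $L^{p}$, and $H^{i}=H^{i,2}$.

\section{The results.}\label{S2}

\subsection{\sf The statements.}

\begin{Theorem}\label{T1} Consider a vacuum CMC flow over $\Sigma$, running in either direction from $k_{0}$ to a finite value $k_{*}$ (excluded), with $k_{0}k_{*}>0$. If $Q_{0}$ is bounded, then the flow extends smoothly beyond $k_{*}$.
\end{Theorem}

\n The non-orientable case follows by passing to the double cover.

To state the estimate on collapse, define the {\it isoperimetric constant}
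\begin{equation}\label{defI}
I(g)=\inf_{0<|\Omega|<V}P(\Omega)\Big(\frac{1}{|\Omega|}+\frac{1}{V-|\Omega|}\Big)^{2/3}.
\end{equation}
It is scale invariant. While $v(r)=|B(o,r)|$ is at most $V/2$ we have $v'\geq I(v/2)^{2/3}$, and therefore
\begin{equation}\label{balls}
|B(o,r)|\geq\min\Big\{\frac{I^{3}r^{3}}{108},\frac{V}{2}\Big\},\qquad diam_{g}(\Sigma)\leq\frac{8V^{1/3}}{I}.
\end{equation}
For $p>3/2$, the {\it $L^{p}$-curvature radius} $r_{C}\in(0,\infty]$ of $g$ is the supremum of the numbers $r$ such that $r^{2p-3}\int_{B(o,r)}|Ric|^{p}dv_{g}\leq 1$ for all $o\in\Sigma$.

\begin{Theorem}\label{T2} For every $p>3/2$ there are $I_{0}>0$ and $C_{0}$, depending only on $p$, with the following property. Let $-N^{2}dt^{2}+g(t)$ be any metric whose slices satisfy $R\geq|K|^{2}-k^{2}$, where $k=tr_{g}K$ need not be constant. Then $\ln I(g(t))$ is locally Lipschitz, and at almost every time at which $I<I_{0}$,
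\begin{equation}\label{main}
\Big|\frac{d}{dt}\ln I\Big|\leq C_{0}\|N\|_{L^{\infty}}\Big(\frac{1}{r_{C}}+\|k\|_{L^{\infty}}+\frac{I}{V^{1/3}}\Big).
\end{equation}
\end{Theorem}

\n The hypothesis says that the energy density is non-negative. Note that only the trace of $K$ appears in (\ref{main}). For CMC flows we get non-collapse under a scale invariant condition which is weaker than that of Theorem \ref{T1}.

\begin{Corollary}\label{C1} Consider a vacuum CMC flow from $k_{0}$ to a finite $k_{*}$, with $k_{0}k_{*}>0$. If $Q_{0}$ is integrable in time, then $I$ is bounded away from zero. Consequently the diameter is bounded, and $|B(o,r)|\geq cr^{3}$ for $r\leq 1$, with $c>0$ independent of $o$ and of time.
\end{Corollary}

\n We do not know whether integrability of $Q_{0}$ also suffices for continuation.

\subsection{\sf Small spheres and the curvature radius.}

We will consider domains $\Omega$ such that, for some $\mu>0$,
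\begin{equation}\label{alm}
P(\Omega)\leq P(\Omega')+\mu\,|\Omega\triangle\Omega'|\quad\mbox{for every set $\Omega'$ of finite perimeter.}
\end{equation}
Three known facts about complete three-manifolds are needed. In them $p>3/2$.

\vs
{\it (Volume comparison, \cite{PW}). For $r<L$,}
\[
\Big(\frac{|B(o,L)|}{L^{3}}\Big)^{\frac{1}{2p}}\leq\Big(\frac{|B(o,r)|}{r^{3}}\Big)^{\frac{1}{2p}}+C(p)\Big(L^{2p-3}\int_{B(o,L)}|Ric|^{p}\Big)^{\frac{1}{2p}}.
\]

{\it (Convergence, \cite{Ya}, \cite[Theorem 5.4]{Pe}). Suppose that $\|Ric\|_{L^{p}(B(o,2))}\leq\Lambda$ and that $|B(y,r)|\geq vr^{3}$ for $y\in B(o,1)$, $r\leq 1$. Then $o$ is the center of a harmonic chart in which $g$ is uniformly equivalent to the Euclidean metric and bounded in $H^{2,p}$. The size of the chart and the bounds depend only on $p$, $\Lambda$ and $v>0$. A pointed sequence having such bounds at each fixed distance from the base points has a subsequence converging, weakly in $H^{2,p}$ and strongly in some $C^{\alpha}$, to a complete limit.}

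\vs
{\it (Almost minimizers, \cite[Part III]{Ma}, and \cite{Si} for H\"older metrics). Suppose that $g_{i}$ converges locally in $C^{\alpha}$ to a smooth metric and that $\Omega_{i}$ satisfies (\ref{alm}) for $g_{i}$, with $\mu_{i}\to 0$. Then a subsequence converges to a set $\Omega_{\infty}$ that minimizes perimeter under compactly supported changes. Its boundary is smooth, and $\partial\Omega_{i}$ converges to it locally, as a $C^{1}$ graph with multiplicity one.}

\vs
The point of the next lemma is that it assumes no lower bound on volume.

\begin{Lemma}\label{L1} There is $a=a(p)\in(0,1)$ such that, if a smooth domain $\Omega\subset(\Sigma,g)$ satisfies (\ref{alm}), then every component $\Su$ of $\partial\Omega$ which is a sphere has
\[
Area(\Su)\geq a\min\{r_{C}^{2},\mu^{-2}\}.
\]
\end{Lemma}

\n{\it Proof:}

Otherwise, after scaling, there are $(\Sigma_{i},g_{i},\Omega_{i},\Su_{i})$ with $Area(\Su_{i})=1$, $r_{C,i}\to\infty$ and $\mu_{i}\to 0$. Choose $\lambda_{i}\to\infty$ with $\lambda_{i}/r_{C,i}\to 0$ and $\lambda_{i}\mu_{i}\to 0$. Let $o_{i},q_{i}\in\Su_{i}$ realize the intrinsic diameter of $\Su_{i}$. Put
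\[
\sigma_{i}=\sup\{\sigma:\ |B(o_{i},r)|\geq r^{3}\mbox{ for all }r\leq\sigma\}\in(0,\infty),\qquad s_{i}=\min\{\sigma_{i},\lambda_{i}\},
\]
and work from now on with the metrics $s_{i}^{-2}g_{i}$. Then $|B(o_{i},1)|\geq 1$, and still $r_{C,i}\to\infty$ and $\mu_{i}\to 0$.

\vs
{\it The limit space.} The integral of $|Ric|^{p}$ over balls of any fixed radius tends to zero. If $y\in B(o_{i},L)$ then $|B(y,L+1)|\geq 1$, so volume comparison gives $|B(y,r)|\geq c(L)r^{3}$ for $r\leq 1$ and $i$ large. Hence a subsequence converges to a complete, flat, oriented manifold $(X,o)$, and $\Omega_{i}$ converges to a minimizing set $\Omega_{\infty}$ with $o\in\partial\Omega_{\infty}$. Let $Y$ be the component of $\partial\Omega_{\infty}$ through $o$. Every compact connected piece of $Y$ containing $o$ is a $C^{1}$ limit of pieces of $\Su_{i}$.

In particular $Area(\Su_{i})=s_{i}^{-2}$ is bounded away from zero. Thus $s_{i}=\sigma_{i}$ for large $i$, which gives $|B(o,1)|=1<4\pi/3$. So $X$ is not $\R^{3}$. It is therefore covered by the quotient of $\R^{3}$ by one translation or screw motion, and $|B(o,L)|\leq CL^{2}$ for $L\geq 1$.

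\vs
{\it The limit surface.} $Y$ is a complete, two-sided, stable minimal surface in a flat manifold. By \cite{FCS} it is totally geodesic, so it is a flat plane, cylinder or torus. Comparison with $\Omega_{\infty}\setminus B(o,L)$ gives, for almost every $L$,
\[
Area(Y\cap B(o,L))\leq\frac{d}{dL}|B(o,L)|.
\]
The right hand side is $O(L)$ along a sequence $L\to\infty$. This excludes the plane, for which the left hand side is at least $\pi L^{2}$. If $Y$ were a torus, then so would be $\Su_{i}$ for large $i$. Hence $Y$ is a cylinder, of circumference $l$ say.

\vs
{\it The contradiction.} For large $i$ the sphere $\Su_{i}$ contains an embedded copy of $(\R/l\mathbb{Z})\times[-10l,10l]$, in which lengths are distorted by at most ten percent and whose central circle $\mathcal{C}$ passes through $o_{i}$. This circle separates $\Su_{i}$, and the two halves of the cylinder lie on different sides. On a side which does not contain $q_{i}$, take a point $y$ at height $5l$ from $\mathcal C$. Every path from $q_{i}$ to $y$ meets $\mathcal{C}$. So, in the intrinsic distance,
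\[
dist(q_{i},y)\geq dist(q_{i},\mathcal{C})+dist(\mathcal{C},y)\geq\big(dist(q_{i},o_{i})-l\big)+4l.
\]
This exceeds the diameter of $\Su_{i}$.\ep

\subsection{\sf Stability and the energy constraint.}

\n{\it Proof of Theorem \ref{T2}:}

Take $I_{0}=a^{1/3}$ and fix a time at which $I<I_{0}$. Write $\psi(v)=v(V-v)/V$ and $\phi=\psi^{2/3}$, so that
\begin{equation}\label{ineq}
P(\Omega')-I\phi(|\Omega'|)\geq 0\quad\mbox{for all }\Omega'.
\end{equation}
The isoperimetric profile of a closed manifold is continuous, and asymptotic to $(36\pi)^{1/3}v^{2/3}$ as $v\to 0$ \cite{BM}. Since $I<1$, equality holds in (\ref{ineq}) for some $\Omega$ with $0<v=|\Omega|\leq V/2$. This is an isoperimetric region, so $\partial\Omega$ is smooth. Put $P=P(\Omega)$.

\vs
{\it The Euler characteristic.} The function $\phi$ is concave and vanishes at $0$ and $V$. As $v\leq V/2$, this gives $\phi(v)-\phi(v')\leq\phi(v)|v-v'|/v$ for all $v'\in[0,V]$. Hence $\Omega$ satisfies (\ref{alm}) with $\mu=P/v$. Moreover $\mu^{2}P=P^{3}/v^{2}\leq I^{3}<a$. By Lemma \ref{L1} every spherical component of $\partial\Omega$ has area at least $ar_{C}^{2}$, and so
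\begin{equation}\label{euler}
\chi(\partial\Omega)\leq\frac{2P}{a\,r_{C}^{2}}.
\end{equation}

{\it Stability.} Let $\eta$, $\Theta$, $H$ and $\kappa$ be the outer normal, the second fundamental form, the mean curvature and the Gaussian curvature of $\partial\Omega$. The first variation of (\ref{ineq}) gives $H=I\phi'(v)=P\phi'/\phi$. The second variation along parallel surfaces gives
\[
\int_{\partial\Omega}|\Theta|^{2}+Ric(\eta,\eta)\leq-P^{3}\frac{\phi''}{\phi}=\frac{1}{2}H^{2}P+\frac{4P^{3}}{3V\psi}\leq\frac{1}{2}H^{2}P+\frac{I^{2}P}{V^{2/3}}.
\]
Here we used $\phi''/\phi=-\frac12(\phi'/\phi)^{2}-4/(3V\psi)$, $P^{2}=I^{2}\psi^{4/3}$ and $\psi\leq V/4$. By the Gauss equation, twice the integrand equals $R-2\kappa+|\Theta|^{2}+H^{2}$. The terms in $H^{2}$ cancel, and Gauss-Bonnet leaves
\[
\int_{\partial\Omega}R\leq 4\pi\chi(\partial\Omega)+2I^{2}V^{-2/3}P.
\]
Together with $R\geq|K|^{2}-k^{2}$ and (\ref{euler}) this yields
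\begin{equation}\label{avK}
\frac{1}{P}\int_{\partial\Omega}|K|^{2}\leq\frac{8\pi}{a\,r_{C}^{2}}+\|k\|_{L^{\infty}}^{2}+\frac{2I^{2}}{V^{2/3}}.
\end{equation}

{\it The time derivative.} On compact intervals $e^{-C|t-s|}g(s)\leq g(t)\leq e^{C|t-s|}g(s)$, so $\ln I$ is locally Lipschitz. Suppose that it is differentiable at our time. With $\Omega$ held fixed, the ratio in (\ref{defI}) is a smooth function of time that touches $I$ from above. The two therefore have the same derivative. Now $\dot P=-\int_{\partial\Omega}N\,tr_{\partial\Omega}K$, and the volume form has logarithmic derivative $-Nk$. Hence
\[
\Big|\frac{d}{dt}\ln I\Big|\leq\|N\|_{L^{\infty}}\Big(\frac{\sqrt2}{P}\int_{\partial\Omega}|K|+\frac23\|k\|_{L^{\infty}}\Big),
\]
and (\ref{main}) follows from (\ref{avK}) and the Cauchy-Schwarz inequality.\ep

\section{Estimates for the Einstein flow.}\label{S3}

\subsection{\sf The gauge and the intrinsic estimates.}

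Reversing the time orientation changes the sign of $K$ and of $k$. So we may assume that $t=k$ increases along $[t_{0},t_{*})$, with $0\notin[t_{0},t_{*}]$. Write $\Sigma_{t}=\{t\}\times\Sigma$. The vacuum equations are $R=|K|^{2}-k^{2}$, $\dv K=0$ and
\begin{equation}\label{flow}
\dot K=-\nabla^{2}N+N(Ric+kK-2K\circ K),\qquad-\Delta N+|K|^{2}N=1.
\end{equation}
The maximum principle gives $0<N\leq 3/k^{2}$. Thus $Nk$ is bounded, and the volume forms $dv_{g(t)}$ are uniformly equivalent to one another.

Let $S$ be any closed space-like hypersurface of a vacuum space-time, with future unit normal $\nu$, second fundamental form $A=-\D\nu$ and mean curvature $H=tr A$. Then, with $\Rm$ measured relative to $\nu$ and $C$ numerical,
\begin{equation}\label{hodge}
\int_{S}|Ric|^{2}+|\nabla A|^{2}+|A|^{4}\leq C\int_{S}|\Rm|^{2}+|\nabla H|^{2}+H^{4}.
\end{equation}
For constant $H$ this is in \cite{Re1,KR}, and the proof is the same in general. If $\lambda_{i}$ are the eigenvalues of $A$ and $sec_{ij}$ the sectional curvatures of $S$ in an eigenframe, integration by parts gives
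\[
\int_{S}|\nabla A|^{2}+\sum_{i<j}sec_{ij}(\lambda_{i}-\lambda_{j})^{2}=\int_{S}\frac12\sum_{i,j,l}(\nabla_{i}A_{jl}-\nabla_{j}A_{il})^{2}+|\dv A|^{2}.
\]
By the Codazzi equation the right hand side is at most $C\int|\Rm|^{2}+|\nabla H|^{2}$. By the Gauss equation $sec_{ij}=-\lambda_{i}\lambda_{j}+O(|\Rm|)$. So the sum on the left is $|A|^{4}-H\,trA^{3}+O(|\Rm||A|^{2})$, and $|Ric|\leq C(|\Rm|+|A|^{2})$. Young's inequality gives (\ref{hodge}).

\vs
\n{\it Proof of Corollary \ref{C1}:}

Take $p=2$. By (\ref{hodge}),
\begin{equation}\label{rC}
1/r_{C}\leq\|Ric\|_{L^{2}}^{2}\leq C(Q_{0}+k^{4}V).
\end{equation}
As $N$, $k$, $V$ and $1/V$ are bounded, Theorem \ref{T2} gives $(\ln I)'\geq-C(1+Q_{0})$ almost everywhere on $\{I<I_{0}\}$. Therefore
\[
I(t)\geq\min\{I(t_{0}),I_{0}\}\exp\Big(-C\int_{t_{0}}^{t}(1+Q_{0})\Big).
\]
The remaining assertions follow from (\ref{balls}).\ep

\subsection{\sf Control of the states.}

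From here until the end of Section \ref{SS4.2} we assume that $Q_{0}$ is bounded. The constants $C,c>0$ may depend on this bound, on $t_{0}$, $t_{*}$ and on the initial state. They do not depend on time, on base points, or on the parameters $r,s,\lambda$ introduced below. ``Definite'' means bounded below by such a constant.

By Corollary \ref{C1}, (\ref{hodge}) and the convergence theorem, every point of every $\Sigma_{t}$ is the center of a harmonic chart of definite size in which $g$ is bounded in $H^{2}\subset H^{1,6}\subset C^{1/2}$. In these charts $\Delta=g^{ij}\partial_{i}\partial_{j}$. So the Sobolev inequalities, and the $H^{2,q}$ elliptic estimates for $2\leq q\leq 6$, hold uniformly. In particular $\|K\|_{H^{1}}+\|K\|_{L^{6}}\leq C$.

\begin{Lemma}\label{L2} We have $c\leq N\leq C$, $\|\nabla N\|_{L^{\infty}}+\|\nabla^{2}N\|_{L^{2}}\leq C$ and
\begin{equation}\label{trace}
\int_{\Sigma}\ \sup_{t_{0}\leq t<t_{*}}|K|^{4}(t,y)\,dv_{g(t_{0})}(y)\leq C.
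\end{equation}
\end{Lemma}

\n{\it Proof:}

A lower bound for $N$ on non-collapsed states is proved in \cite{Re1}; here is a short argument. The solution of $(1-\Delta)\theta=-|K|^{2}$ is bounded, because $|K|^{2}$ is bounded in $L^{3}$. Moreover $(-\Delta+|K|^{2})e^{\theta}\leq-\theta e^{\theta}<1$. Hence $N\geq e^{\theta}\geq c$.

The lapse equation bounds $N$ in $H^{2,3}$. The Green function of a harmonic coordinate ball $\mathcal B$ satisfies $|\nabla_{z}G(z,z')|\leq C|z-z'|^{-2}$, because the coefficients are H\"older continuous \cite{GW}. At the center of $\mathcal B$ we get, by Hardy's inequality,
\[
|\nabla N|\leq C+C\int_{\mathcal B}\frac{|K|^{2}}{|z|^{2}}\,dz\leq C+C\|K\|_{H^{1}}^{2}\leq C.
\]
Finally, (\ref{flow}) gives $|\partial_{t}|K|^{4}|\leq C|K|^{3}(|\nabla^{2}N|+|Ric|+|K|^{2})$. Both factors on the right are bounded in $L^{2}(\Sigma_{t})$, and integration in $t$ gives (\ref{trace}).\ep

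\vs
\n Since the components of $\D T$ are $-K$ and $\nabla\ln N$, we have $|\D T|\leq Cm$, where $m=1+|K|$.

\subsection{\sf Space-time charts.}

As $K$ is not bounded pointwise, coordinates transported along the normal lines may degenerate. Instead of a coordinate $\xi$ we transport $(1-\Delta)\xi$.

\begin{Lemma}\label{L3} There are $t_{1}<t_{*}$ and $r_{1}>0$ such that, for every $o\in\Sigma$, the line $[t_{1},t_{*})\times\{o\}$ has a neighborhood $\mathcal{U}_{o}$ in $[t_{1},t_{*})\times\Sigma$ with a diffeomorphism $(t,x):\mathcal{U}_{o}\to[t_{1},t_{*})\times\{x\in\R^{3}:|x|<r_{1}\}$ satisfying
\begin{equation}\label{chart}
x(t,o)=0,\qquad|\partial_{t}x|\leq\frac{N}{10},\qquad\frac12|w|\leq|dx(w)|\leq 2|w|\ \ \mbox{for $w$ tangent to }\Sigma_{t}.
\end{equation}
\end{Lemma}

\n{\it Proof:}

Let $t_{1}$ be arbitrary for now, and let $\epsilon=1/100$. Take harmonic coordinates $z^{a}$ for $g(t_{1})$, centered at $o$, with $|g^{ab}-\delta^{ab}|\leq\epsilon$ (in matrix norm) on a ball of definite size. Take fixed cut-off functions $\zeta,\zeta_{0}$ supported in this ball, with values in $[0,1]$, such that $\zeta_{0}(0)=1$ and $\zeta=1$ near the support of $\zeta_{0}$. At time $t_{1}$ set $\xi^{0}=\zeta_{0}(z)$ and $\xi^{a}=\zeta(z)z^{a}$. The four functions $f^{\alpha}=(1-\Delta_{g(t_{1})})\xi^{\alpha}$ are bounded by $C$. For $t\geq t_{1}$ define
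\[
\xi^{\alpha}(t)=(1-\Delta_{g(t)})^{-1}f^{\alpha}.
\]
Then $\xi^{\alpha}(t)$ is bounded in $H^{2,6}$, and so in $C^{1,1/2}$, in the harmonic charts of $g(t)$. Differentiating in $t$, and using $\dv K=0$ and $dk=0$, we find
\[
(1-\Delta)\dot\xi=2N\langle K,\nabla^{2}\xi\rangle+2K(\nabla N,\nabla\xi)-k\langle\nabla N,\nabla\xi\rangle.
\]
The right hand side is bounded in $L^{2}$. Hence $\dot\xi$ is bounded in $H^{2}\subset C^{1/2}$.

Consider the matrix of functions $M^{ab}=\xi^{0}(\langle\nabla\xi^{a},\nabla\xi^{b}\rangle-\delta^{ab})$. It is bounded in $C^{1/2}$ on each slice, and $|M(t_{1})|\leq\epsilon$. Also $\|\dot M\|_{L^{2}}\leq C$, so $\|M(t)-M(t_{1})\|_{L^{2}}\leq C(t_{*}-t_{1})$. If $|M(t)|>3\epsilon$ at some point, then $|M(t)-M(t_{1})|>\epsilon$ on a $g(t)$-ball of definite radius, and so of definite volume. This is impossible when $t_{*}-t_{1}$ is small. Taking $t_{*}-t_{1}$ smaller if needed, we also have $\xi^{0}(t,o)\geq 3/4$.

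It follows that $\xi^{0}\geq 1/2$ and $|\langle\nabla\xi^{a},\nabla\xi^{b}\rangle-\delta^{ab}|\leq 6\epsilon$ on $B_{g(t)}(o,r_{2})$, for a definite $r_{2}$. Put $x^{a}(t,y)=\xi^{a}(t,y)-\xi^{a}(t,o)$. On that ball $|\partial_{t}x|\leq Cr_{2}^{1/2}$, which is at most $N/10$ after decreasing $r_{2}$. Decrease $r_{2}$ once more. By the $C^{1,1/2}$ bound and the inverse function theorem, $x(t,\cdot)$ is then injective on the ball and its image contains $\{|x|<r_{1}\}$, with $r_{1}$ definite.\ep

\vs
Let $S=\{t=u(y)\}$ be a space-like graph over $\Sigma$ with $t_{1}<u<t_{*}$, and let $\gamma=-{\bf g}(\nu,T)\geq 1$ be its {\it tilt}. Call $S$ {\it admissible} if $\gamma\leq 2$. The volume form of $S$ at $y$ is $\gamma^{-1}dv_{g(u(y))}$. So for admissible $S$ it is uniformly equivalent to $dv_{g(t_{0})}$, and (\ref{trace}) gives
\begin{equation}\label{mL4}
\|m\|_{L^{4}(S)}\leq C.
\end{equation}

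By (\ref{chart}) the lines $\{x=const\}$ of $\mathcal{U}_{o}$ are time-like. Each one crosses $S$ exactly once, so $x$ is a chart from $S\cap\mathcal{U}_{o}$ onto $\{|x|<r_{1}\}$. A vector $b\,\partial_{t}+w$ tangent to an admissible $S$ has $N|b|\leq\frac{\sqrt3}{2}|w|$. Thus both its length and the length of its image under $dx$ are comparable to $|w|$. Every point of $S$ is therefore the center of a chart of radius $r_{1}$ in which the induced metric is uniformly equivalent to the Euclidean one.

Two consequences hold uniformly on admissible graphs. One is the Sobolev inequality $\|\varphi\|_{L^{6}}\leq C\|\varphi\|_{H^{1}}$. The other is the De Giorgi-Moser estimate \cite[Theorem 8.17]{GT}: if $\Delta\varphi\geq-f+\dv Y$ on $S$, then for $0<\rho\leq r_{1}$
\begin{equation}\label{moser}
\sup_{S}\varphi\leq C\big(\rho^{-3/2}\|\varphi\|_{L^{2}}+\rho^{1/2}\|f\|_{L^{2}}+\rho^{1/4}\|Y\|_{L^{4}}\big).
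\end{equation}

\subsection{\sf Slices which are maximal on a ball.}

The hypothesis on $Q_{0}$ does not directly bound the curvature on any hypersurface other than the $\Sigma_{t}$. For this reason we construct a whole foliation of partly maximal slices, and choose one leaf by averaging.

\begin{Proposition}\label{P1} Let $r>0$ be sufficiently small, let $\tau=r^{5/4}$ and let $o\in\Sigma$. Then there is an admissible graph $S\subset\{t_{*}-4\tau\leq t\leq t_{*}-\tau\}$ with $H=0$ on the part of $S\cap\mathcal{U}_{o}$ where $|x|\leq r$, and with
\[
\int_{S}|Ric|^{2}+|\nabla A|^{2}+|A|^{4}\leq C.
\]
\end{Proposition}

\n{\it Proof:}

Let $\omega=\omega_{0}(x/r)$ on $\mathcal{U}_{o}$, extended by zero. Here $\omega_{0}$ is a fixed cut-off with values in $[0,1]$, equal to one on the unit ball and supported in the ball of radius two. For $s\in[t_{*}-3\tau,t_{*}-2\tau]$ and $\lambda\in[0,1]$ we will solve
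\begin{equation}\label{pmc}
H=s(1-\lambda\omega),
\end{equation}
starting from the solution $\Sigma_{s}$ at $\lambda=0$. A variation $\delta u$ of the graph has normal speed $\varphi=N\gamma\,\delta u$. At a solution, the linearization of (\ref{pmc}) is
\[
\mathcal{L}\varphi=-\Delta\varphi+W\varphi,\qquad W=|A|^{2}+s\lambda\,\nu(\omega).
\]

{\it Step 1. The linear operator.} Let $S$ be an admissible solution and let $Z$ be its intersection with the support of $\omega$. Then $|Z|\leq Cr^{3}$ and $|\nu(\omega)|\leq C/r$. Outside $Z$ we have $|A|^{2}\geq s^{2}/3$. Hence $W\geq c-(C/r){\bf 1}_{Z}$. Since
\[
\frac1r\int_{Z}\varphi^{2}\leq\frac1r|Z|^{2/3}\|\varphi\|_{L^{6}}^{2}\leq Cr\|\varphi\|_{H^{1}}^{2},
\]
we get $\int\varphi\mathcal{L}\varphi\geq c\|\varphi\|_{H^{1}}^{2}$ for small $r$. So $\mathcal{L}$ is invertible and obeys the maximum principle. The same argument shows that $-\Delta+1-\omega$ is uniformly coercive.

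If $\mathcal{L}\varphi=f\geq 0$, then $\varphi\geq 0$, $\|\varphi\|_{L^{2}}\leq C\|f\|_{L^{2}}$ and $\Delta\varphi\geq-f-(C/r){\bf 1}_{Z}\varphi$. The last term has $L^{2}$-norm at most $Cr^{1/2}\sup\varphi$, and can be absorbed in (\ref{moser}). Thus
\begin{equation}\label{sup}
0\leq\varphi\leq C\|f\|_{L^{2}}.
\end{equation}

{\it Step 2. The height.} Along a path of admissible solutions starting at $\Sigma_{s}$ we have $\mathcal{L}(N\gamma\,\partial_{\lambda}u)=-s\omega$. The right hand side has a fixed sign and $L^{2}$-norm at most $Cr^{3/2}$. By (\ref{sup}),
\begin{equation}\label{height}
|\partial_{\lambda}u|+|u-s|\leq Cr^{3/2}.
\end{equation}

{\it Step 3. The tilt.} We use Bartnik's identity for $\Delta\gamma$ \cite{Ba}, in divergence form. Write $T=\gamma\nu+T^{\|}$, so that $T^{\|}=-N\nabla u$ and $|T^{\|}|^{2}=\gamma^{2}-1$. In an orthonormal frame of $S$ put $\pi_{ij}={\bf g}(\D_{i}T,e_{j})$ and $\beta_{i}={\bf g}(\D_{i}T,\nu)$. Both are bounded by $Cm$, and
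\[
\nabla_{i}\gamma=A_{ij}T^{\|}_{j}-\beta_{i},\qquad\nabla_{i}T^{\|}_{j}=\pi_{ij}+\gamma A_{ij}.
\]
Using $\dv A=dH$ we obtain
\[
\Delta\gamma=\gamma|A|^{2}+\langle A,\pi\rangle-H\,tr\,\pi-\gamma H^{2}+\dv Y,\qquad Y=HT^{\|}-\beta.
\]
As $|H|\leq C$, it follows that
\begin{equation}\label{tilt}
\Delta\gamma\geq\tfrac12|A|^{2}-Cm^{2}+\dv Y,\qquad|Y|\leq Cm.
\end{equation}
On the other hand, by (\ref{mL4}) and (\ref{height}),
\[
\int_{S}\frac{\gamma^{2}-1}{N}=-\int_{S}\langle T^{\|},\nabla u\rangle=\int_{S}(u-s)(tr\,\pi+\gamma H)\leq Cr^{3/2}.
\]
So $\|\gamma-1\|_{L^{2}}\leq Cr^{3/4}$. Apply (\ref{moser}) to $\gamma-1$ with $\rho=r^{1/4}$, using (\ref{mL4}) and (\ref{tilt}). The result is $\gamma\leq 1+Cr^{1/16}$.

\vs
{\it Step 4. Existence.} For small $r$, Steps 2 and 3 give $|u-s|\leq\tau/2$ and $\gamma\leq 3/2$ along any path of admissible solutions starting at $\Sigma_{s}$. These graphs are uniformly space-like and lie in a compact part of the smooth space-time. Hence (\ref{pmc}) is uniformly elliptic on them, and they are bounded in $C^{\infty}$ \cite[Chapters 6 and 13]{GT}. (These last bounds depend on $r$ and are used only for existence.) So the set of $\lambda$ reached by the path is closed. It is open by Step 1 and the implicit function theorem, which also shows that the path is unique and depends smoothly on $s$. Let $S_{s}=\{t=u_{s}\}$ be the solution at $\lambda=1$.

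\vs
{\it Step 5. The leaves are uniformly spaced.} The function $\varphi=N\gamma\,\partial_{s}u_{s}$ satisfies $\mathcal{L}\varphi=1-\omega$. We claim that $\varphi\geq c$. By (\ref{tilt}),
\[
\Delta(2\gamma)\geq W-f+2\dv Y,\qquad f=Cm^{2}+|s\,\nu(\omega)|,\qquad\|f\|_{L^{2}}\leq C.
\]
Solve $(-\Delta+1-\omega)\vartheta=-f+2\dv Y$. Coercivity bounds $\vartheta$ in $H^{1}$, and then (\ref{moser}) applied to $\pm\vartheta$ gives $|\vartheta|\leq C$. The bounded function $\theta=2\gamma+\vartheta$ satisfies $\Delta\theta\geq W-C(1-\omega)$. Therefore
\[
\mathcal{L}e^{\theta}\leq e^{\theta}(W-\Delta\theta)\leq C(1-\omega)=C\mathcal{L}\varphi.
\]
The maximum principle gives $\varphi\geq e^{\theta}/C$. This proves the claim, and so $\partial_{s}u_{s}\geq c$.

\vs
{\it Step 6. Choice of the leaf.} Change variables from $s$ to $t=u_{s}(y)$ on each normal line. Step 5 gives
\[
\int_{t_{*}-3\tau}^{t_{*}-2\tau}\Big(\int_{S_{s}}|\Rm|^{2}\Big)ds\leq C\int_{t_{*}-4\tau}^{t_{*}-\tau}Q_{0}\,dt\leq C\tau.
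\]
So $\int_{S}|\Rm|^{2}\leq C$ for some leaf $S=S_{s}$. As $\gamma\leq 2$, the norms relative to $T$ and to $\nu$ are comparable. Finally $\int_{S}|\nabla H|^{2}\leq Cr^{-2}|Z|\leq C$, and (\ref{hodge}) completes the proof.\ep

\section{Applications to General Relativity.}\label{S4}

\subsection{\sf The bounded $L^{2}$ curvature theorem on a ball.}

We use the extension theorem of \cite{Cz1} followed by the small data theorem of \cite{KRS}. This combination is the one in \cite[Section 3]{Cz2}; see also \cite[Theorems 1.3 and 3.12]{CG}.

\vs
{\it (Local existence). There is $\epsilon_{0}>0$ such that any smooth maximal vacuum data $(h,A)$ on the closed unit ball of $\R^{3}$ with $\|h-\delta\|_{H^{2}}+\|A\|_{H^{1}}\leq\epsilon_{0}$ extend to smooth, asymptotically flat, maximal vacuum data on $\R^{3}$. The maximal globally hyperbolic development of the extension contains a smooth region $[0,1]\times\R^{3}$, starting at the initial slice, with metric $-n^{2}dt'^{2}+h(t')$ and $n\geq 1/2$.}

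\vs
\n Here $n$ is the lapse of the maximal foliation, normalized to tend to one at infinity. Its lower bound comes from the estimate $\|n-1\|_{L^{\infty}}\leq C\epsilon_{0}$, which is established in the proof of the small data theorem \cite{KRS,Sz}.

We also use the uniqueness theorem of Choquet-Bruhat and Geroch \cite{CBG} in its local form: in a maximal development, the domain of dependence of an open subset of a space-like Cauchy surface is the maximal development of the data on that subset.

\begin{Lemma}\label{L4} Let ${\bf M}$ be a maximal vacuum development with a space-like Cauchy surface $S$. Suppose that the data on a closed coordinate ball $\{|z|\leq 1\}\subset S$ are as above, and let $\mathcal{K}=\{|z|\leq 1/2\}$. Then the points of the future domain of dependence $D^{+}(\mathcal{K})$ whose Lorentzian distance from $S$ is at most $1/4$ lie in a compact subset of ${\bf M}$.
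\end{Lemma}

\n{\it Proof:}

The assertion concerns only the domain of dependence of $\{|z|<1\}$, so we may work in the development of the extended data. Call $\mathcal{W}$ the set in question. If $(t',z)\in[0,1)\times\R^{3}$ belongs to $\mathcal{W}$, then following its normal line to the past shows that $z\in\mathcal{K}$ and $t'\leq 1/2$. Any point of $\mathcal{W}$ is joined to $\mathcal{K}$ by a time-like curve lying in $\mathcal{W}$. By continuity this curve cannot leave $[0,1/2]\times\mathcal{K}$. Hence $\mathcal{W}$ is contained in $D^{+}(\mathcal{K})\cap([0,1/2]\times\mathcal{K})$. This set is compact, because $D^{+}(\mathcal{K})$ is closed, and it lies in the domain of dependence of $\{|z|<1\}$.\ep

\subsection{\sf The Bel-Robinson energy and the Cauchy problem.}\label{SS4.2}

\n{\it Proof of Theorem \ref{T1}:}

Regard $[t_{0},t_{*})\times\Sigma$ as a subset of the maximal development ${\bf M}$ of the initial state. We first show that it has compact closure in ${\bf M}$.

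Let $o\in\Sigma$ and let $S$ be the Cauchy surface given by Proposition \ref{P1}, with induced metric $h$. Its Ricci tensor is bounded in $L^{2}$. As $S$ is admissible, its balls of radius $\rho\leq 1$ have volume at least $c\rho^{3}$. So there is a harmonic chart $z$ of definite size, centered at the point of $S$ over $o$, in which $h$ is bounded in $H^{2}$, $A$ is bounded in $H^{1}$ and $h_{ij}(0)=\delta_{ij}$. The charts $x$ and $z$ are uniformly bi-Lipschitz and have the same center. Hence there are constants $c_{1},c_{2}>0$ such that, on $S$,
\[
\{|x|\leq 2c_{2}r\}\subset\{|z|\leq c_{1}r/2\}\subset\{|z|\leq c_{1}r\}\subset\{|x|<r\}.
\]
Scale the space-time so that $\{|z|\leq c_{1}r\}$ becomes the unit ball. The data on it are maximal. By the embeddings $H^{2}\subset C^{1/2}$ and $H^{1}\subset L^{6}$, the scaled data satisfy $\|h-\delta\|_{H^{2}}+\|A\|_{H^{1}}\leq Cr^{1/2}$. Thus Lemma \ref{L4} applies when $r$ is small.

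Return to the original scale and consider
\[
\mathcal{W}_{o}=\{t_{*}-\tau\leq t<t_{*},\ |x|\leq c_{2}r\}\subset\mathcal{U}_{o}.
\]
By (\ref{chart}), $|dx/dt|\leq C$ along causal curves. A past inextendible causal curve from $\mathcal{W}_{o}$ reaches $S$ within a time $4\tau$. Along it, $x$ changes by at most $C\tau$, and the proper time elapsed is at most $C\tau$. Since $\tau=r^{5/4}$, we can fix $r$, independently of $o$, so small that $C\tau\leq\min\{c_{2}r/2,\,c_{1}r/4\}$. Then the curve meets $S$ inside $\{|z|\leq c_{1}r/2\}$, and Lemma \ref{L4} shows that $\mathcal{W}_{o}$ has compact closure in ${\bf M}$.

The normal lines are causal. So $\mathcal{W}_{o}$ contains $[t_{*}-\tau,t_{*})\times\{y\}$ whenever $(t_{*}-\tau,y)\in\mathcal{U}_{o}$ and $|x(t_{*}-\tau,y)|<c_{2}r/2$. These points $y$ form a neighborhood of $o$, and finitely many such neighborhoods cover $\Sigma$. Therefore all the slices $\Sigma_{t}$ lie in one compact subset of ${\bf M}$.

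The rest is standard. Closed space-like hypersurfaces of bounded constant mean curvature in a compact subset of a globally hyperbolic space-time are uniformly space-like \cite{Ba,Ge}, and hence bounded in $C^{\infty}$ as graphs. The $\Sigma_{t}$ move monotonically, so they converge smoothly to a space-like slice of constant mean curvature $t_{*}$. As $t_{*}\neq 0$, the operator $-\Delta+|K|^{2}$ is invertible on it. The implicit function theorem gives a smooth CMC foliation around that slice, parametrized by the mean curvature. By the uniqueness in that theorem, its leaves agree with $\Sigma_{t}$ for $t<t_{*}$ close to $t_{*}$. This extends the flow.\ep

\subsection{\sf Long-time flows.}

In the expanding direction the scale invariant form of the energy is $Q_{0}/|k|$. A bound on it gives global existence and also limits the speed of collapse.

\begin{Corollary}\label{C2} Consider the maximal vacuum CMC flow running in the expanding direction from a state with $k_{0}<0$ and volume $V_{0}$. Suppose that $Q_{0}\leq\Lambda|k|$ along it. Then the flow is defined on all of $[k_{0},0)$, and $I\geq c|k|^{b}$ for some $c>0$, where $b=C(1+\Lambda+|k_{0}|^{3}V_{0})$ and $C\geq 1$ is numerical.
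\end{Corollary}

\n{\it Proof:}

The first assertion follows from Theorem \ref{T1}. From $0<N\leq 3/k^{2}$ we get $V\geq V_{0}$ and $|k|^{3}V\leq|k_{0}|^{3}V_{0}$. By (\ref{rC}), $1/r_{C}\leq C(\Lambda+|k_{0}|^{3}V_{0})|k|$. So (\ref{main}) gives $(\ln I)'\geq-b/|k|$ almost everywhere on the set of times where $I<\min\{I_{0},|k|V_{0}^{1/3}\}$. Thus $I/|k|^{b}$ is non-decreasing on each interval of that set. Outside the set it is bounded below, because $b\geq 1$.\ep

\vs
Collapse at a polynomial rate does occur, so $I$ need not stay bounded below as $k\to 0$.

\begin{Example}{\rm Let ${\bf g}=-d\sigma^{2}+\sigma^{2}d\theta_{1}^{2}+d\theta_{2}^{2}+d\theta_{3}^{2}$ be the flat Kasner solution over the three-torus. Here $k=-1/\sigma$ and $Q_{0}=0$. The region $\{0<\theta_{1}<\pi\}$ has constant perimeter, and it and its complement have volume proportional to $\sigma$. Hence $I\leq C|k|^{2/3}$.}
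\end{Example}

\end{document}
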